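\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\aaa}{\mathbb{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PSU}{\operatorname{PSU}}
\newcommand{\Sp}{\operatorname{Sp}}
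\newcommand{\MC}{\operatorname{MC}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Covering groups of $\PSL_n(p)$ and $\PSU_n(p)$]{Covering groups of $\PSL_n(p)$ and $\PSU_n(p)$ as regular Galois groups over $\mathbb{Q}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge 3$ and every prime $p\ge 5$, we realize $\SL_n(p)$ regularly over $\qq$ unless $p\equiv -1 \bmod 12$, and $\SU_n(p)$ unless $p\equiv 1\bmod 12$. The same holds for the corresponding $p$-adic groups. In particular, $\SL_n$ is the monodromy group of a geometric representation of the absolute Galois group of $\qq$ for all $n\ge 3$.
\end{abstract}
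\maketitle

\section{Introduction and main result}

A Galois realization of a simple group over $\qq$ usually does not lift to its covering groups. Already for the single group $M_{22}$, the full cover was obtained only in \cite{Koenig}, by a close study of the embedding obstructions. The most familiar covering groups of all are the groups $\SL_n(p)$. Their centers have unbounded order, so that a case by case study of obstructions is not an option.

The rigidity method yields these groups over $\qq^{\mathrm{ab}}$ (Belyi, see \cite[Chapter II]{MM}). Over $\qq$, the known realizations of classical groups (\cite[Chapters II, III]{MM}, \cite{DR1}) mostly give no control over the determinant. The first regular realizations of $\PSL_n(q)$ with $\gcd(n,q-1)>2$ are due to Dettweiler \cite{De1}. Dettweiler and Reiter \cite{DR3} realized $\SL_n(q)$ for odd $q>3$ and $n>8\varphi(q-1)+11$; see \cite{De2} for a bound of the same shape. For given $n$, such bounds leave only finitely many $q$. Recently Nesterov \cite{Ne} obtained simple groups $\PSL_n(q)$ and $\PSU_n(q)$ for even $n$, under congruence conditions on $n$ and $q$. His representations have a non-trivial power of the cyclotomic character in their determinant, and are used to realize the projective groups only.

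We prove the following theorem, in which $n$ and $p$ are independent of each other.

\begin{thm}
\label{thm:main}
Let $n\ge 3$ and let $p\ge 5$ be a prime.
\begin{itemize}
\item[a)] If $p\not\equiv -1\bmod 12$, then $\SL_n(p)$ and $\SL_n(\zz_p)$ are Galois groups of $\qq$-regular extensions of $\qq(t)$.
\item[b)] If $p\not\equiv 1\bmod 12$, then $\SU_n(p)$ and $\SU_n(\zz_p)$ are Galois groups of $\qq$-regular extensions of $\qq(t)$.
\end{itemize}
\end{thm}

Here $\SU_n(\zz_p)$ is the special unitary group of a unimodular Hermitian form over the unramified quadratic extension of $\zz_p$. For $p\ge5$, the groups $\SL_n(p)$ and $\SU_n(p)$ are the full covering groups of $\PSL_n(p)$ and $\PSU_n(p)$. So the theorem covers these simple groups and all their perfect central extensions. In every dimension, each of a) and b) applies to three quarters of all primes, and every prime $p\ge 5$ falls under at least one of them. Theorem \ref{thm:detail} below is more precise: the branch points can be chosen independently of $p$.

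Tang \cite{Ta} raised the question whether $\SL_n$ is the Zariski closure of the image of a {\it geometric} $p$-adic representation of $G_\qq$. For $n=2$, the Fontaine--Mazur conjecture predicts that it is not. For large $n$, examples can be extracted from \cite{De1} and \cite{DR3}. Our construction answers the question for all $n\ge 3$.

\begin{cor}
\label{cor:geom}
Each of the $p$-adic groups in Theorem \ref{thm:main} is the image of an $n$-dimensional representation of $G_\qq$ which is a subquotient of $H^2_c(Z_{\overline{\qq}},\overline{\qq}_p)(1)$, for some smooth surface $Z$ over $\qq$.
\end{cor}

The proof uses two successive middle convolutions, as in \cite{De1} and \cite{DR3}. We start from a sheaf of rank two which does not depend on $p$, and twist it by the square root of a variable polynomial. The use of such families of quadratic twists, and of their unipotent elements to exclude imprimitive monodromy, follows Hall \cite{Hall}; Zywina \cite{Zy2} applied them to orthogonal Galois groups. The main point here is the determinant. We choose the family so that the determinant is a {\it versal} cyclic character of the parameter space. Whatever its unknown constant part may be, it then becomes trivial on a cover which is still a rational variety. If $4$ divides $n$, the character is not versal, and we find the constant from an automorphism of order four of a surface. No computer calculations are needed.

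\section{Prerequisites}

\subsection{Linear groups containing pseudo-reflections}

Let $p\ge 5$. An element $g\in \GL_n(\overline{\ff}_p)$ is a {\it pseudo-reflection} if $\rk(g-1)=1$. It is then either diagonalizable (a {\it homology}) or unipotent (a {\it transvection}). We call $g$ {\it quadratic} if $(g-1)^2=0$. We need three known facts.

\begin{prop}
\label{prop:known}
Let $p\ge 5$ and $n\ge 3$. Below, $q$ denotes a power of $p$.
\begin{itemize}
\item[a)] {\rm (Dickson, \cite[Thm.\ 2.8.4]{Go})} Two transvections in $\SL_2(\overline{\ff}_p)$ with different fixed lines generate a conjugate of some $\SL_2(q)$.
\item[b)] {\rm (Zalesskii--Serezhkin, \cite{ZS})} A finite irreducible subgroup of $\SL_n(\overline{\ff}_p)$ generated by transvections is conjugate to some $\SL_n(q)$, $\SU_n(q)$ or $\Sp_n(q)$.
\item[c)] {\rm (\cite[Thm.\ 1.3]{Va})} No proper closed subgroup of $\SL_n(\zz_p)$, resp.\ $\SU_n(\zz_p)$, maps onto $\SL_n(p)$, resp.\ $\SU_n(p)$.
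\end{itemize}
\end{prop}

\begin{lemma}
\label{lem:group}
Let $p\ge 5$, $n\ge 3$, and let $G$ be an absolutely irreducible subgroup of $\GL_n(p)$, resp.\ of the unitary group $\mathrm{U}_n(p)\le \GL_n(p^2)$. Assume that $G$ is generated by homologies and quadratic elements, and that it contains a homology $s$ of order $\ge 3$ and a quadratic element $g\neq 1$. Then $G$ contains $\SL_n(p)$, resp.\ $\SU_n(p)$.
\end{lemma}

\begin{proof}
Set $V=\overline{\ff}_p^{\,n}$.

{\it Step 1: A normal subgroup $R$ of $G$ containing a pseudo-reflection is irreducible.} By Clifford's theorem, $V$ is a sum of irreducible $R$-modules. The pseudo-reflection acts non-trivially on exactly one summand, which therefore has multiplicity one. So the summands are pairwise non-isomorphic, and $G$ permutes them transitively. A quadratic element fixes each summand. Otherwise it would permute $p$ of them cyclically, and its minimal polynomial would have degree at least $p$. Since $g\ne 1$ is unipotent, the summands must have dimension at least $2$. But then a homology cannot move a summand either. Hence there is only one summand.

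{\it Step 2: The $G$-conjugates of the spectral projector of $s$ span $\End(V)$.} Write $s=1+(\xi-1)\pi$, where $\pi=v\otimes f$ with $v\in V$, $f\in V^*$ and $f(v)=1$. Let $M$ be the span of the $G$-conjugates of $\pi$. Conjugation by $s$ has the three distinct eigenvalues $1,\xi,\xi^{-1}$ on $\End(V)$, and $[\pi,\cdot\,]$ acts on the eigenspaces as $0,1,-1$. Thus $M=M_0\oplus M_1\oplus M_{-1}$ accordingly, and $[\pi,M]\subseteq M$. The same holds for all conjugates of $\pi$, so $M$ is a Lie algebra. By Step 1, it acts irreducibly on $V$.

We have $M_{-1}=B\otimes f$ and $M_1=v\otimes A$ with subspaces $B\subseteq \ker f$ and $A\subseteq v^\perp$. The space $\langle v\rangle+B$ is stable under $M_1$ and $M_{-1}$. It is stable under $M_0$ too, since $[M_0,M_{-1}]\subseteq M_{-1}$. Hence $B=\ker f$, and dually $A=v^\perp$. Finally $[b\otimes f,v\otimes \alpha]=b\otimes\alpha-\alpha(b)\pi$ for $b\in B$ and $\alpha\in A$. This gives $M=\End(V)$.

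{\it Step 3: $G$ contains a transvection.} Write $g=1+\nu$. By Step 2, we may replace $s$ by a conjugate so that $f(\nu v)=\tr(\pi\nu)\neq 0$. As $\nu^2=0$, we obtain
$$V=V_2\oplus V',\qquad V_2=\langle v,\nu v\rangle,\qquad V'=\ker f\cap\ker (f\circ\nu).$$
Both summands are stable under $H=\langle s,g\rangle$, and $s$ is trivial on $V'$. The quotient of $H$ by the normal closure of $s$ is cyclic, so the commutator group $H'$ is trivial on $V'$. On $V_2$, the elements $g$ and $sgs^{-1}$ are transvections with different fixed lines. By Proposition \ref{prop:known}a), they generate a perfect group there. So some element of $H'$ acts on $V_2$ as $g$ does, and this element is a transvection of $V$.

{\it Step 4.} Let $G_0$ be the normal subgroup generated by the transvections of $G$. By Step 1, Proposition \ref{prop:known}b) applies to it. If $G_0$ were symplectic, then $s$ would be a similitude of the form. Its eigenvalues $\xi,1,\dots,1$ would be permuted by some map $x\mapsto c/x$, which is impossible as $n\ge3$ and $\xi\ne\pm1$. The traces of $\SL_n(q)$ and $\SU_n(q)$ generate $\ff_q$ and $\ff_{q^2}$ respectively. So $G_0=\SL_n(p)$ in the linear case. In the unitary case, all $h\in G$ satisfy $\tr(h^{-1})=\tr(h)^p$. This excludes $\SL_n(q)$, in which $\tr(h)$ and $\tr(h^{-1})$ can be prescribed independently. So $G_0=\SU_n(p)$.
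\end{proof}

\subsection{Cyclic characters}

From now on, $E=\qq(\sqrt{-D})$ with $D\in\{1,3\}$. Let $\cO$ be its ring of integers, $\mu=\cO^\times$, and $w=|\mu|\in\{4,6\}$. For a prime $p\ge5$, choose a prime $\lambda$ of $E$ above $p$. Let $\Lambda$ be the completion of $\cO$ at $\lambda$, with residue field $\ff$. Note that $\mu$ injects into $\ff^\times$. Sheaves will be lisse \'etale sheaves of free $\Lambda$-modules, and we identify those of rank one with characters of the fundamental group.

For a unit $r$ on a $\qq$-variety, $\cK(r)$ denotes the quadratic character belonging to $\sqrt{r}$. Let $T$ be the norm one torus of $E/\qq$. It is a rational curve, and $T_E=\mathbb{G}_m$. The isogeny $v\mapsto v^w$ of $T$ has kernel $\mu\subset T(\qq)$, so it is a Galois cover {\it over $\qq$} with group $\mu$. It defines a $\mu$-valued character of $\pi_1(T)$, whose pullback under a morphism $u$ to $T$ we denote by $\cT(u)$. Then $\cT(uu')=\cT(u)\cT(u')$. The local monodromy at a simple zero of $u$ is a generator $\xi$ of $\mu$, and at a simple pole it is $\xi^{-1}$.

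\begin{lemma}
\label{lem:versal}
Every $\kappa\in\Hom(G_\qq,\mu)$ equals $\cT(u_0)\cK(r_0)$ for some $u_0\in T(\qq)$ and $r_0\in \qq^\times$.
\end{lemma}

\begin{proof}
The sequence $T(\qq)\to H^1(\qq,\mu)\to H^1(\qq,T)$ is exact, and its first map is $u_0\mapsto\cT(u_0)$. The group $H^1(\qq,T)$ is killed by $2$, as $T$ splits over $E$. By the Kummer sequence for $v\mapsto v^2$, it is therefore the image of $H^1(\qq,\{\pm1\})$. Choose $r_0$ such that $\cK(r_0)$ and $\kappa$ have the same image in it.
\end{proof}

\subsection{Parabolic cohomology and middle convolution}

For a sheaf $\cH$ on a dense open subset $j:V\hookrightarrow\pp^1$, we write $H^1_{\mathrm{par}}(\cH)=H^1(\pp^1_{\overline{\qq}},j_*\cH)$. This is the image of $H^1_c(V_{\overline\qq},\cH)$ in $H^1(V_{\overline\qq},\cH)$.

\begin{prop}
\label{prop:par}
Let $X$ be a smooth $\qq$-variety, and let $\cH$ be a sheaf of rank $m$ on the complement in $\pp^1\times X$ of a divisor which is finite \'etale over $X$. Assume that on the geometric fibers, the following hold:
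\begin{itemize}
\item[i)] $\cH/\lambda$ is irreducible and non-constant.
\item[ii)] For each local monodromy $A$, the rank of $A-1$ is the same over $E_\lambda$ as over $\ff$.
\end{itemize}
Then the groups $H^1_{\mathrm{par}}(\cH_x)$ are the stalks of a lisse sheaf of free $\Lambda$-modules on $X$, of rank $\sum_A\rk(A-1)-2m$. Its formation commutes with reduction modulo $\lambda$. The sheaf obtained from $\cH^\vee$ is its dual, twisted by $\Lambda(-1)$.
\end{prop}

\begin{proof}
All ramification is tame, so the higher direct images of $j_*\cH$ are lisse and commute with base change (see \cite{DW}). By ii), the functor $j_*$ commutes with reduction modulo $\lambda$, for $\cH$ as well as for $\cH^\vee$. By i), the reductions have no $H^0$ and no $H^2$. So $H^1$ is free and commutes with reduction. The rank is given by the Euler characteristic, and the last claim is Poincar\'e duality.
\end{proof}

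Now let $K$ be a field of characteristic $\ne 2$, let $S\subset\mathbb{C}$ be finite, and let $\cG$ be a local system of $K$-vector spaces on $\mathbb{C}\setminus S$. The {\it middle convolution} $\MC(\cG)$ (with the quadratic character) is the local system on $\mathbb{C}\setminus S$ with stalk $H^1_{\mathrm{par}}(\cG\otimes\cK(x-t))$ at $t$. Denote the local monodromies of $\cG$ and $\MC(\cG)$ by $A_s$ and $B_s$, for $s\in S\cup\{\infty\}$.

\begin{prop}[Katz, Dettweiler--Reiter]
\label{prop:mc}
Assume that $\cG$ is absolutely irreducible, and that $A_s\neq1$ for at least two $s\in S$.
\begin{itemize}
\item[a)] $\MC(\cG)$ is absolutely irreducible, and $\MC(\MC(\cG))\cong\cG$.
\item[b)] $\MC(\cG)$ has rank $\sum_{s\in S}\rk(A_s-1)-\dim\ker(A_\infty+1)$.
\item[c)] For $s\in S$, the action of $B_s$ on $\im(B_s-1)$ is isomorphic to the action of $-A_s$ on $\im(A_s-1)$.
\end{itemize}
\end{prop}

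In characteristic zero, this is due to Katz \cite{Katz}. For the matrix version of $\MC$ over an arbitrary field, see \cite[Thm.\ 2.4]{DR2} and \cite[Lemma 4.1]{DR1}. The two versions are identified in \cite[Thm.\ 1.1]{DR2}, by a calculation with crossed homomorphisms which is valid over any coefficient field (cf.\ \cite{De1}).

\section{Regular Galois realizations with group $\SL_n(p)$ and $\SU_n(p)$}

Fix $n\ge 3$ and $E$. We set $\Gamma_p=\SL_n(\zz_p)$ if $p$ splits in $E$, and $\Gamma_p=\SU_n(\zz_p)$ if $p$ is inert. Its reduction $\SL_n(p)$, resp.\ $\SU_n(p)$, is denoted by $\overline{\Gamma}_p$.

\subsection{A family of quadratic twists and its monodromy}

Define integers $d,e,k$ by the following table. Its last column, in which $a$ is the leading coefficient of a polynomial $P$, will be used in Section \ref{sec:det}.
$$
\begin{array}{c|c|c|c|c}
n \bmod 4 & d & e & k & r(P)\\ \hline
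0 & 1 & 0 & n/2 & 1\\
1 & 1 & 0 & (n+1)/2 & a\\
2 & 2 & 0 & n/2 & a\,P(0)\\
3 & 1 & 1 & (n-1)/2 & a
\end{array}
$$
Thus $k$ is even in the first row and odd in the others. Also $k\ge2$ if $e=0$, and $k\ge 3$ if $d=2$.

Set $\theta=\sqrt{-D}$ if $d=1$, and $\theta=2+\sqrt{-D}$ if $d=2$. Let $\tau=\theta^d\notin\qq$ and $N(x)=(x-\tau)(x-\overline\tau)$. Let $S=\{\tau,\overline\tau\}$ if $d=1$, and $S=\{\tau,\overline\tau,0\}$ if $d=2$. On the $y$-line minus $\{\theta,\overline\theta\}$, consider the character
$$\cL=\cT\Big(\frac{y-\theta}{y-\overline\theta}\Big)^{1+ew/2}.$$
It is defined over $\qq$. Its local monodromies are $\zeta:=(-1)^e\xi\ne\pm1$ at $\theta$, and $\zeta^{-1}$ at $\overline\theta$. By Proposition \ref{prop:par}, we obtain a sheaf $\cF$ of rank $2$ on $\aaa^1_\qq\setminus S$ with stalks
$$\cF_x=H^1_{\mathrm{par}}\big(\cL\otimes\cK(y^d-x)\big).$$

\begin{lemma}
\label{lem:seed}
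Over $E_\lambda$ as well as over $\ff$, the sheaf $\cF$ is geometrically absolutely irreducible. Its local monodromy is $\diag(-\zeta,1)$ at $\tau$, and $\diag(-\zeta^{-1},1)$ at $\overline\tau$. It is a transvection at $0$ (if $d=2$), and the negative of a transvection at $\infty$.
\end{lemma}

\begin{proof}
Let $\cG$ be the direct image of $\cL$ under $y\mapsto y^d$. Geometrically, $\cF=\MC(\cG)$ by the projection formula. If $d=2$, then $\cL$ and its pullback under $y\mapsto-y$ have disjoint ramification. So $\cG$ is absolutely irreducible, with local monodromies $\diag(\zeta^{\pm1},1)$ at $\tau,\overline\tau$ and $\diag(-1,1)$ at $0$. For both values of $d$, Proposition \ref{prop:mc}a) and c) now give all claims except the last.

Applying Proposition \ref{prop:mc}b) to $\MC(\cF)=\cG$ gives $d=(d+1)-\dim\ker(B_\infty+1)$. So $B_\infty$ has a one-dimensional eigenspace for $-1$. Since $\det B_\infty=1$ by the product relation, $-B_\infty$ is a transvection.
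\end{proof}

Let $U\subset\aaa^{k+1}_\qq$ be the variety of separable polynomials $P(x)$ of degree exactly $k$ having no zero in $S$. We put
$$\cH_P=\cF\otimes\cK(N^eP),\qquad \cW_P=H^1_{\mathrm{par}}(\cH_P)(1).$$
By Lemma \ref{lem:seed}, the hypotheses of Proposition \ref{prop:par} hold. So the $\cW_P$ form a sheaf $\cW$ on $U$. In the rank formula, each of $\tau,\overline\tau$ contributes $1+e$, the point $0$ contributes $1$ if $d=2$, and each root of $P$ contributes $2$. The point $\infty$ contributes $2$ if $k$ is even, and $1$ if $k$ is odd. In each row of the table, the sum of these numbers is $n+4$. Hence $\cW$ has rank $n$.

\begin{prop}
\label{prop:mono}
The geometric monodromy group of $\cW/\lambda$ contains $\overline\Gamma_p$. If $p$ is inert in $E$, then $\pi_1(U)$ preserves a unimodular Hermitian form on $\cW$.
\end{prop}

\begin{proof}
Fix a separable polynomial $P_0$ of degree $k-1$ without zeros in $S$, and restrict $\cW$ to the line $P=P_0(x)(x-t)$. Geometrically, this restriction is $\MC(\cF\otimes\cK(N^eP_0))$. By Proposition \ref{prop:mc}, it is absolutely irreducible, also modulo $\lambda$. Its local monodromies at the finite singular points are as follows.
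\begin{itemize}
\item[i)] At $\tau$ and $\overline\tau$, if $e=0$: homologies with eigenvalue $\xi$, resp.\ $\xi^{-1}$.
\item[ii)] At $\tau$ and $\overline\tau$, if $e=1$: the product of such a homology and a transvection commuting with it. Indeed, here $A_\tau=\diag(-\xi,-1)$, so $B_\tau$ acts on the plane $\im(B_\tau-1)$ with eigenvalues $\xi$ and $1$.
\item[iii)] At $0$, if $d=2$: a homology with eigenvalue $-1$.
\item[iv)] At each of the $k-1$ roots of $P_0$: a quadratic element $B$ with $\rk(B-1)=2$.
\end{itemize}

Assume that $p$ is inert, and let $\sigma$ be the non-trivial automorphism of $\Lambda$ over $\zz_p$. It carries $\cL$ to $\cL^{\vee}$ and fixes the quadratic characters. Using duality twice, we get $\cF^\sigma\cong\cF^\vee(-1)$ and then $\cW^\sigma\cong\cW^\vee$, as sheaves over $\qq$. So $\pi_1(U)$ preserves a perfect sesquilinear form. By Schur's lemma, this form is unique up to a unit. By Hilbert's Theorem 90, it can therefore be scaled to a Hermitian one.

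Now let $p$ be arbitrary, and let $G$ be the geometric monodromy group modulo $\lambda$ on our line. It is generated by the elements i)--iv). In ii), the two factors have coprime orders, so both lie in $G$. Thus $G$ is generated by homologies and quadratic elements, and contains a homology of order $w\ge 4$. A quadratic element $\ne1$ is provided by ii) if $e=1$, and by iv) if $e=0$. Lemma \ref{lem:group} completes the proof.
\end{proof}

We will also use a description of $\cW_P$ by a surface. For $P\in U(\qq)$, let $V\subset\aaa^1$ be the complement of $S$ and of the roots of $P$. Let $B\subset V\times\pp^1$ be the open set on which the $\mu$-valued character
$$\cR=\cL(y)\otimes\cK\big((y^d-x)N(x)^eP(x)\big)$$
is unramified. Each fiber of $B\to V$ has four punctures, and $\cR$ is ramified at all of them. Hence the direct images of $\cR$ on $V$, with and without compact supports, are both equal to $\cH_P$ placed in degree $1$. With coefficients in $E_\lambda$, it follows that $H^i_c(B_{\overline\qq},\cR)=H^{i-1}_c(V_{\overline\qq},\cH_P)$, which vanishes for $i\neq2$, and that
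\begin{equation}
\label{eq:surface}
\cW_P(-1)=\im\big(H^2_c(B_{\overline\qq},\cR)\to H^2(B_{\overline\qq},\cR)\big).
\end{equation}

\subsection{The determinant}
\label{sec:det}

Let $\delta=\det\cW$. Define $u:U\to T$ by $u(P)=P(\tau)/P(\overline\tau)$, and let $r$ be as in the table.

\begin{lemma}
\label{lem:geomdet}
There is a character $\kappa:G_\qq\to\Lambda^\times$ such that $\delta=\kappa\cdot\cT(u)\,\cK(r)$.
\end{lemma}

\begin{proof}
We must show that $\delta$ and $\cT(u)\cK(r)$ agree on the geometric fundamental group. The complement of $U$ consists of the hyperplanes $P(s)=0$ for $s\in S$, the hyperplane $a=0$, and (for $k\geq 2$) the discriminant hypersurface. The group $H_1(U(\mathbb{C}),\zz)$ is generated by small loops around these components.

The line in the proof of Proposition \ref{prop:mono} meets $P(s)=0$ transversally, away from the other components. By i)--iii), the values of $\delta$ on the loops for $s=\tau,\overline\tau,0$ are $\xi,\xi^{-1},-1$.

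At a general point of the discriminant, two roots of $P$ meet outside $S$. The module $\cW_P$ is a direct summand of the parabolic cohomology of the curve $z^2=P(x)$, with coefficients in the pullback of $\cF\otimes\cK(N^e)$. This curve acquires a node, near which the coefficients are constant. By the Picard--Lefschetz formula, the monodromy is unipotent. So $\delta$ has the value $1$ on this loop.

Finally, the loop $c\mapsto cP$, $|c|=1$, acts on $\cW_P$ as $-1$. It winds once around each of the hyperplanes. So the value of $\delta$ on the loop around $a=0$ is $(-1)^{n+d-1}$. All these values agree with those of $\cT(u)\cK(r)$.
\end{proof}

The next lemma is a variant of \cite[Thm.\ I]{De1}. Over our two fields, it can be proved without Hecke characters.

\begin{lemma}
\label{lem:finite}
The character $\kappa$ has values in $\mu$, and as such it is independent of $p$ and $\lambda$.
\end{lemma}

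\begin{proof}
Fix $P\in U(\qq)$. It suffices to prove the same for the determinant $\delta_P$ of $G_\qq$ on $\cW_P$. Let $\ell$ be a sufficiently large prime, and $\Frob_\ell$ a geometric Frobenius element. By the trace formula, $\det(1-X\Frob_\ell\mid H^2_c(B_{\overline\qq},\cR))$ is the inverse of the $L$-function of $\cR$ on $B$ over $\ff_\ell$. It therefore lies in $\cO[X]$ and is independent of $\lambda$.

By Deligne \cite[1.8.1, 3.2.3]{Del}, the sheaf $\cH_P$ is pure of weight $1$, and the quotient $\cW_P(-1)$ of $H^1_c(V_{\overline\qq},\cH_P)$ is pure of weight $2$. The kernel of the quotient map consists of local invariants, and has weights $\le 1$. So the eigenvalues on $\cW_P(-1)$ are exactly those reciprocal roots of our polynomial all of whose conjugates have absolute value $\ell$. Their product $b_\ell$ thus lies in $\cO$, is independent of $\lambda$, and has norm $\ell^{2n}$.

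If $\ell$ is inert in $E$, it follows that $\delta_P(\Frob_\ell)=b_\ell/\ell^n$ is a unit of $\cO$. By Chebotarev's theorem, $\delta_P$ maps the coset $G_\qq\setminus G_E$ into $\mu$, in a way independent of $\lambda$. This coset generates $G_\qq$.
\end{proof}

If $r\ne 1$, then Lemmas \ref{lem:versal} and \ref{lem:finite} will allow us to absorb $\kappa$ into $u$ and $r$. If $r=1$, we need to know $\kappa$ itself.

\begin{lemma}
\label{lem:four}
If $4\mid n$, then $\kappa=1$.
\end{lemma}

\begin{proof}
Here $d=1$, $e=0$, $\overline\theta=-\theta$, and $k$ is even. Choose an even polynomial $P\in U(\qq)$, for example $\prod_{j=1}^{k/2}(x^2-j^2)$. Then $u(P)=1$, so $\kappa$ is the determinant of $G_\qq$ on $\cW_P$. Let $Z\to B$ be the \'etale cover given by
$$v^w=\frac{y-\theta}{y+\theta}\quad(v\in T),\qquad z^2=(y-x)P(x).$$
It is Galois over $\qq$ with group $\mu\times\{\pm1\}$. Let $H$ be the image of $H^2_c(Z_{\overline\qq},E_\lambda)$ in $H^2(Z_{\overline\qq},E_\lambda)$. By \eqref{eq:surface}, $\cW_P(-1)\otimes E_\lambda$ is the isotypic component $H_\chi$ of a character $\chi$ which is non-trivial on $\{\pm1\}$. The cup product on $H$ is symmetric and non-degenerate, and it pairs $H_\chi$ with $H_{\chi^{-1}}$.

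Over $\qq(i)$, the surface $Z$ has the automorphism
$$\iota:(x,y,v,z)\mapsto(-x,-y,v^{-1},iz).$$
It acts on $\mu\times\{\pm1\}$ by inversion, so $\iota^*H_\chi=H_{\chi^{-1}}$. Its square is $z\mapsto-z$, which acts on $H_\chi$ as $-1$. Hence $\langle h,h'\rangle=h\cup\iota^*h'$ is a non-degenerate form on $H_\chi$. It is alternating, because
$$\langle h',h\rangle=\iota^*h'\cup(\iota^2)^*h=-\langle h,h'\rangle.$$
The Galois conjugate of $\iota$ is $\iota^{-1}$, which acts on $H_\chi$ as $-\iota^*$. So $G_\qq$ acts on $\cW_P$ by symplectic similitudes with multiplier $\cK(-1)$. Its determinant is then $\cK(-1)^{n/2}=1$.
\end{proof}

\begin{prop}
\label{prop:cover}
There is a geometrically irreducible, finite \'etale abelian cover $Y\to U$, independent of $p$, such that $Y$ is $\qq$-rational and $\delta$ is trivial on $\pi_1(Y)$.
\end{prop}

\begin{proof}
By Lemmas \ref{lem:versal} and \ref{lem:finite}, we may write $\kappa=\cT(u_0)\cK(r_0)$ with $u_0,r_0$ independent of $p$. If $4\mid n$, we take $u_0=r_0=1$ by Lemma \ref{lem:four}. Then $\delta=\cT(u_0u)\cK(r_0r)$. Define $Y$ by the equations
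$$v^w=u_0\,u(P)\quad (v\in T),\qquad s^2=r_0\,r(P),$$
omitting the variable $s$ and the second equation if $4\mid n$. Clearly $\delta$ is trivial on $\pi_1(Y)$.

Let $\alpha+\beta x$ be the remainder of $P$ modulo $N$. Then $u=(\alpha+\beta\tau)/(\alpha+\beta\overline\tau)$, so $u^*\qq(T)=\qq(\alpha/\beta)$. We claim that $\alpha/\beta$ and $r$ (resp.\ $\alpha/\beta$ alone, if $4\mid n$) can be completed to a set of algebraically independent generators of $\qq(U)$.
\begin{itemize}
\item If $k=1$, then $r=a=\beta$ and $\qq(U)=\qq(\alpha/\beta,r)$.
\item If $k\geq 2$, then $\alpha,\beta,a$ are independent linear forms in $P$. This settles the remaining cases with $d=1$.
\item If $d=2$, then $k\ge3$, so $\alpha,\beta,a,P(0)$ are independent linear forms. We may use $r=aP(0)$ as a generator in place of $P(0)$.
\end{itemize}
This proves the claim. Passing to $Y$ replaces $\alpha/\beta$ by a rational parameter for $v\in T$, replaces $r$ by $s$, and leaves the other generators unchanged. So $Y$ is geometrically irreducible and $\qq$-rational.
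\end{proof}

\subsection{The main result}

Theorem \ref{thm:main} is contained in the following statement. Indeed, a prime $p\ge 5$ splits in one of $\qq(i)$, $\qq(\sqrt{-3})$ unless $p\equiv-1\bmod 12$, and it is inert in one of them unless $p\equiv 1\bmod 12$.

\begin{thm}
\label{thm:detail}
Let $n\ge3$, and let $E$ be $\qq(i)$ or $\qq(\sqrt{-3})$. There exists a $\qq$-regular Galois extension of $\qq(t)$ with finitely many branch points and with group $\prod_{p\ge5}\Gamma_p$, where $\Gamma_p=\SL_n(\zz_p)$ for $p$ split in $E$, and $\Gamma_p=\SU_n(\zz_p)$ for $p$ inert in $E$.
\end{thm}

\begin{proof}
Let $Y$ be as in Proposition \ref{prop:cover}, and let $\rho_p$ be the representation of $\pi_1(Y)$ on $\cW$. It has determinant $1$, and it is unitary if $p$ is inert. So its image lies in $\Gamma_p$. The group $\pi_1(Y_{\overline\qq})$ contains the commutator subgroup of $\pi_1(U_{\overline\qq})$, and $\overline\Gamma_p$ is perfect. Hence, by Proposition \ref{prop:mono}, $\pi_1(Y_{\overline\qq})$ maps onto $\overline\Gamma_p$. By Proposition \ref{prop:known}c), it maps onto $\Gamma_p$.

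Identify a dense open subset $Y_0$ of $Y$ with an open subset of $\aaa^{k+1}_\qq$. By the Zariski--Lefschetz theorem, all lines in a dense open subset of the Grassmannian meet $Y_0$ in a curve $C$ for which $\pi_1(C_{\overline\qq})\to\pi_1(Y_{\overline\qq})$ is onto. Choose such a line defined over $\qq$. Then for every $p\ge5$,
$$\rho_p(\pi_1(C_{\overline\qq}))=\rho_p(\pi_1(C))=\Gamma_p.$$
By Proposition \ref{prop:known}c), the only simple quotient of $\Gamma_p$ is $\PSL_n(p)$, resp.\ $\PSU_n(p)$. These groups are non-abelian and pairwise non-isomorphic. By Goursat's lemma, $\pi_1(C_{\overline\qq})$ therefore maps onto $\prod_{p\geq 5}\Gamma_p$. The fixed field of the kernel of $\prod_p\rho_p$ on $\pi_1(C)$ is the desired extension of $\qq(C)=\qq(t)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:geom}]
By Hilbert's irreducibility theorem, there is a point of $C(\qq)$ at which $G_\qq$ maps onto $\overline\Gamma_p$. By Proposition \ref{prop:known}c), it then maps onto $\Gamma_p$. The representation in question is $\cW_P$, where $P\in U(\qq)$ is the image of this point. By \eqref{eq:surface}, we may take for $Z$ a finite \'etale cover of $B$ trivializing $\cR$.
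\end{proof}

\begin{remark}
Theorem \ref{thm:main} leaves out one residue class of primes in each of its two parts, and I do not know how to remove this restriction. Other imaginary quadratic coefficient fields may well make the exceptional sets smaller. However, any finite list of such fields leaves a positive density of primes which are inert in all of them, and another which split in all of them. The case $n=2$ is not touched at all. An $\SL_2(p)$-extension of $\qq$ has a totally real $\PSL_2(p)$-subextension. So although $\PSL_2(p)$ is a Galois group over $\qq$ for all $p\geq 5$ (\cite{Zy1}), its double cover has so far been realized only for individual primes, most recently for $p=13$ and $p=19$ (\cite{Kar}).
\end{remark}

\end{document}
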